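\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\m}{{\sf m}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Hess}{{\rm Hess}\,}

\begin{document}

\title[Clamped plates in positive curvature]{Principal frequency of clamped plates under positive Ricci curvature: a L\'evy--Gromov inequality in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Lord Rayleigh's conjecture for clamped plates on ${\sf RCD}(N-1,N)$ spaces, for all $N$ above an absolute constant and all domains of at most half the total volume: the principal frequency is at least that of the spherical cap with the same volume fraction. Equality holds only for polar balls in spherical suspensions, and this rigidity is stable. The proof combines Bochner's inequality with needle decomposition, and does not use the two-ball reduction. By a different argument we show that on the round sphere of any dimension $n\geq7$, caps are the unique minimizers for every volume.
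\end{abstract}
\maketitle

\section{Introduction}

Lord Rayleigh \cite{Ray} conjectured in 1877 that the disc has the lowest tone among clamped plates of given area. For an open set $\Omega\subset\mathbb R^n$ and a ball $\Omega^\star$ of the same volume, the conjecture reads
\begin{equation}\label{ray}
\Lambda(\Omega):=\inf_{u\in W^{2,2}_0(\Omega)\setminus\{0\}}\frac{\int(\Delta u)^2}{\int u^2}\geq\Lambda(\Omega^\star).
\end{equation}
Szeg\H o \cite{Sz} proved it when the first eigenfunction has one sign, which is not always the case. Talenti \cite{Ta} symmetrized the positive and negative parts separately and arrived at a problem on two balls. This led Nadirashvili \cite{Na} to \eqref{ray} for $n=2$, and Ashbaugh and Benguria \cite{AB} to \eqref{ray} for $n=2,3$. Ashbaugh and Laugesen \cite{AL} showed that the two-ball problem cannot give \eqref{ray} for $n\geq4$. In 2026, Suragan \cite{Su} and Dai, Sun and Zhang \cite{DSZ1} settled $n=4,5$. They compare the plate with the membrane on the same domain, through a transformation of $(u,|\nabla u|)$ of the kind introduced for buckling by Tang and Zhang \cite{TZ}; see also \cite{DSZ2}. That functional comparison fails for $n=6$, see \cite{Su}.

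On curved spaces the known results rest on the two-ball problem. Krist\'aly \cite{K1} treated small plates in nonpositive curvature for $n=2,3$. Krist\'aly and Mondino \cite{KM} obtained a sharp, rigid and stable inequality on $\RCD(0,N)$ spaces with $N$ close to $2$ or $3$. Under ${\rm Ric}\geq n-1$, Krist\'aly \cite{K2} treated all volumes for $n=2,3$, and volume fractions above a threshold $v_n$ for $n\geq4$. His numerical tests indicate that $v_n\leq1/2$ and that $1/2$ is the limiting value. He asked whether the threshold can be removed, noting that this requires a new approach.

The aim of this paper is to treat the range $(0,1/2]$ in high dimensions. Let $(X,{\sf d},\m)$ be an $\RCD(N-1,N)$ space with $\m(X)=1$; other positive Ricci bounds follow by scaling. For open $\Omega\subset X$, set as in \cite{KM}
$$\Lambda_\m(\Omega)=\inf_{u\in H^{2,2}_0(\Omega)\setminus\{0\}}\frac{\int(\Delta u)^2\dd\m}{\int u^2\dd\m}.$$
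The model space is $[0,\pi]$ with the probability density $\rho=c_N\sin^{N-1}r$. For $V\in(0,1)$ define $R$ by $\int_0^R\rho=V$. Let $\Lambda_N(V)$ be the principal frequency of $[0,R)$ in the model, and $U$ its eigenfunction, extended by zero.

\begin{theorem}\label{main}{\rm(L\'evy--Gromov inequality for clamped plates)}
There is an absolute constant $N_0$ with the following property. Let $N\geq N_0$, $0<V\leq1/2$, and let $(X,{\sf d},\m)$ be an $\RCD(N-1,N)$ space with $\m(X)=1$. Every $u\in D(\Delta)$ with $\m(\{u\neq0\})\leq V$ satisfies
\begin{equation}\label{ineq}
\int(\Delta u)^2\dd\m\geq\Lambda_N(V)\int u^2\dd\m .
\end{equation}
In particular, $\Lambda_\m(\Omega)\geq\Lambda_N(V)$ for every open $\Omega\subset X$ with $\m(\Omega)=V$.
\end{theorem}

The proof has two steps. First, Bochner's inequality bounds the energy below by a first-order functional of $(|u|,|\nabla u|)$. It involves a homogeneous function read off from $U$ through the ratio $|\nabla u|/|u|$; this device comes from \cite{TZ,Su,DSZ2}. Second, instead of comparing with a membrane, we restrict the functional to the needles of Klartag \cite{Kl} and Cavalletti and Mondino \cite{CM}. On a needle it is controlled by an explicit solution of a Hamilton--Jacobi inequality. The nodal domains of $u$ are never separated.

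\begin{theorem}\label{rigid}{\rm(Sharpness, rigidity and stability)}
Let $N\geq N_0$ and $0<V\leq1/2$.
\begin{itemize}
\item[(i)] If $X$ is a spherical suspension over an $\RCD(N-2,N-1)$ space and $x_0$ is a pole, then $\Lambda_\m(B_R(x_0))=\Lambda_N(V)$.
\item[(ii)] If equality holds in \eqref{ineq} for some $u\neq0$, then $X$ is such a suspension and $u$ is a multiple of $U({\sf d}(x_0,\cdot))$ for a pole $x_0$.
\item[(iii)] For every $\varepsilon>0$ there is $\delta=\delta(\varepsilon,N,V)>0$ such that, if $\m(\Omega)=V$ and $\Lambda_\m(\Omega)\leq\Lambda_N(V)+\delta$, then $X$ is within measured Gromov--Hausdorff distance $\varepsilon$ of such a suspension.
\end{itemize}
\end{theorem}

On the round sphere, the volume restriction disappears and the dimension bound is explicit.

\begin{theorem}\label{sphere}{\rm(Round spheres)}
Let $X=\mathbb S^n$ with normalized volume, $N=n\geq7$ and $0<V<1$. Then \eqref{ineq} holds for every $u\in W^{2,2}(\mathbb S^n)$ with $\m(\{u\neq0\})\leq V$. Equality holds only for multiples of $U({\sf d}(x_0,\cdot))$, $x_0\in\mathbb S^n$.
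\end{theorem}

Letting $V\to0$ gives \eqref{ray} for $n\geq7$. The proof of Theorem \ref{sphere} averages second variations over conformal fields, in the manner of Lawson and Simons \cite{LS} and Xin \cite{Xi}, with fields tangent to the spheres around a geometric median. Compare Kalaj's work \cite{Ka} on the Gromov--Ros conjecture, which also works around a geometric median.

These results fall short of the full conjecture. The constant $N_0$ is effective but large, and we have not optimized it. We do not treat general spaces with $N<N_0$ or $V>1/2$, nor spheres of dimension $4$, $5$ or $6$. The large-volume result of \cite{K2} is not used.

\section{Preliminaries}

\subsection{Second-order calculus}
Let $D(\Delta)$ be the domain of the Laplacian in $L^2(\m)$. The space $H^{2,2}_0(\Omega)$ is the closure, in the norm $\|\Delta u\|_{L^2}$, of the Lipschitz functions in $D(\Delta)$ with compact support in $\Omega$. Its elements lie in $D(\Delta)$ and vanish a.e.\ outside $\Omega$.

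Let $u\in D(\Delta)$ and $p=|\nabla u|$. Then $\Hess u\in L^2$, $p\in H^{1,2}$ and $p\nabla p=\Hess u(\nabla u)$, see \cite{Gi,DGP}. If $n\leq N$ denotes the dimension of the tangent module, Han's Bochner inequality \cite{Ha}, integrated and extended by density, gives
\begin{equation}\label{boch}
\int(\Delta u)^2\dd\m\geq\int\Big(|\Hess u|^2+\frac{(\Delta u-{\rm tr}\,\Hess u)^2}{N-n}+(N-1)p^2\Big)\dd\m .
\end{equation}
When $n=N$, one has $\Delta u={\rm tr}\,\Hess u$ and the middle term is omitted.

\subsection{Needle decomposition}\label{needles}
A \emph{needle} is an interval $(0,D)$ with a positive probability density $h$ such that $Y=h^{1/(N-1)}$ satisfies $Y''+Y\leq0$ in distributions. Normalized restrictions to subintervals are again needles. The L\'evy--Gromov inequality \cite{CM}, applied on a needle, says that
\begin{equation}\label{LG}
\int_0^xh=\int_0^r\rho\quad\Longrightarrow\quad h(x)\geq\rho(r).
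\end{equation}

Let $A\subset X$ be Borel with $0<\m(A)<1$. By \cite[Theorem 5.1]{CM}, applied to $1_A-\m(A)$, there is a disintegration $\m=\int\m_q\dd q$ with these properties. Almost every $\m_q$ is a needle carried by a geodesic, $\m_q(A)=\m(A)$, and a fixed $1$-Lipschitz function $\varphi$ has slope one along these geodesics.

If $\phi\in H^{1,2}$, there are Lipschitz functions $\phi_i\to\phi$ whose slopes converge to $|\nabla\phi|$ in $L^2(\m)$, see \cite{AGS}. Along a subsequence both convergences hold in $L^2(\m_q)$ for a.e.\ $q$. So $\phi$ is locally absolutely continuous on a.e.\ needle, with $|\phi'|\leq|\nabla\phi|$. Applying this to rational combinations of $\phi_1,\phi_2\in H^{1,2}$, we get, a.e.\ on a.e.\ needle,
\begin{equation}\label{lin}
|\alpha\phi_1'+\beta\phi_2'|\leq|\alpha\nabla\phi_1+\beta\nabla\phi_2|\quad\text{for all }\alpha,\beta\in\mathbb R.
\end{equation}

\subsection{The model space}
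Write $c=\cot r$ and $H=(N-1)c$, so that $\Delta U=U''+HU'$. Put $k^4=\Lambda_N(V)$ and $P=-U'$.

\begin{lemma}\label{model}
Let $N>4$ and $0<V<1$. The eigenfunction $U$ is unique up to a factor, and can be chosen with $U,P>0$ on $(0,R)$ and $P'(R)<0$. On $[0,R]$ one has $U=v+w$, where $v,w$ are smooth and even, $\Delta v=-k^2v$, $\Delta w=k^2w$, and $w$ is positive and increasing. The function $\Lambda_N$ is strictly decreasing.
\end{lemma}

\begin{proof}
Since
\begin{equation}\label{energy}
\int(\Delta U)^2\rho=\int\big(P'^2+(N-1)(1+c^2)P^2\big)\rho,
\end{equation}
replacing $U$ by $\int_r^R|P|$ gives a minimizer with $P\geq0$. The functions $v=(k^2U-\Delta U)/2k^2$ and $w=(k^2U+\Delta U)/2k^2$ solve the stated equations. They are regular at $0$, because $r^{2-N}\notin L^2(\rho)$. Differentiating $\Delta U=k^2(w-v)$ gives
\begin{equation}\label{Peq}
P''+HP'-(N-1)(1+c^2)P=-k^2(w'-v')=-\frac{k^4}{\rho}\int_0^rU\rho<0 .
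\end{equation}
Hence $P$ has no double zero in $(0,R]$, so $P>0$ on $(0,R)$ and $2k^2w(R)=-P'(R)>0$. A regular solution of $\Delta w=k^2w$ that is positive somewhere is positive and increasing. Every minimizer is a combination of $v$ and $w$ vanishing at $R$, which gives uniqueness. A function supported in a smaller interval is therefore not a minimizer, which gives strict monotonicity.
\end{proof}

\section{Fine properties of the model eigenfunction}\label{fine}

In this section $R\leq\pi/2$ and $N\geq8$. Constants in $O(\cdot)$ are absolute.

\subsection{Differential identities}
On $(0,R)$ put $T=\tan^2r$ and
$$s=\frac PU,\quad g=cs,\quad j=c-\frac{P'}P,\quad\psi=g-1-cj,\quad y=k^2+2k^2\frac{w'}P,\quad f=\frac{w'}w,\quad W=\frac Uw .$$
Let $\kappa=k^2/N$ and $\kappa_0=g(0)$. The function $\chi=-\Delta U/U=k^2-2k^2/W$ is decreasing. It equals $s(Nc-j)$, and $\chi(0)=N\kappa_0$. The right-hand side of \eqref{Peq} is $-yP$, and $(yP)'+HyP=k^4U$. These facts give
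\begin{gather}
s'=s(c+s-j)=s\,\frac{1+c^2+\psi}c,\qquad g'=s\psi=c\,[Tg(g-1)-Ng+\chi],\label{sg}\\
j'=j^2-(N+1)cj+y-N,\qquad(ys)'+Hys=k^4+ys^2,\label{jy}\\
y-k^2=f\,(j-Nc+k^2/s).\label{yf}
\end{gather}
As $r\to R$, one has $U\sim k^2w(R)(R-r)^2$, $s\sim2/(R-r)$ and $y/s\to f(R)/2$.

The function $\cos r$ is positive on $(0,\pi/2)$ and satisfies $\Delta\cos r=-N\cos r$. Likewise $\sin r\cos r$ is a positive eigenfunction of the operator in \eqref{Peq}, with eigenvalue $-(2N+2)$. Picone's inequality and \eqref{energy} give $k^4\int U^2\rho\geq(2N+2)\int P^2\rho\geq N(2N+2)\int U^2\rho$. Thus
\begin{equation}\label{kappa}
\kappa\geq\sqrt2,\qquad y\geq k^2>N .
\end{equation}

The functions $f$ and $\gamma=cf$ are defined on all of $(0,\pi/2)$, and
\begin{equation}\label{gam}
f'=k^2-f^2-Hf,\qquad\gamma'=c\,[k^2-N\gamma-T\gamma(\gamma+1)],\qquad\gamma(0)=\kappa .
\end{equation}
Near $0$ we have $f'>0$ and $\gamma'<0$. At a zero of $f'$ we would have $f''>0$, and at a zero of $\gamma'$ we would have $\gamma''<0$. So $f$ increases and $\gamma$ decreases.

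\begin{proposition}\label{mono}
One has $0<j<s$, $s'>0$, $g>1$ and $\psi\geq\min\{0,g-2\}$. If $k^2\geq2N+2$, then $\psi\geq0$.
\end{proposition}

\begin{proof}
The function $Q=P/\sin r$ satisfies $(\sin^{N+1}r\,Q')'=-(y-N)\sin^{N+1}r\,Q<0$. Hence $j=-Q'/Q>0$. Put $\xi=cj$. From $(cP)'=-(1+\xi)P$ we get
\begin{equation}\label{avg}
g(r)=1+\frac{\int_r^R\xi P}{\int_r^RP}>1 .
\end{equation}
Next, $[\rho(w''P-w'P')]'=\rho(k^2+y)w'P>0$. So $y'>0$ on $(0,R)$, and $y''(0)>0$. By \eqref{jy},
$$\xi'=c\,[T\xi(\xi-1)-(N+2)\xi+y-N].$$
Thus $\xi''>0$ at any point where $\xi'=0$ and $\xi\geq1$. Moreover $\xi(0)=(y(0)-N)/(N+2)$ and $(N+4)\xi''(0)=2\xi(0)(\xi(0)-1)+y''(0)$. It follows that $\xi$ increases from the first point at which $\xi\geq1$, and this point is $0$ if $k^2\geq2N+2$. From that point on, \eqref{avg} gives $\psi\geq0$. Before it, $\psi>g-2$. In all cases $\psi>-1$, which means $s>j$ and gives $s'>0$.
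\end{proof}

\subsection{Size estimates}

\begin{proposition}\label{size}
Where $c\geq4k/N$, one has $g\leq2\kappa$ and $g\leq\kappa_0+4\kappa^2T/N$. On all of $(0,R)$, one has $s\leq14y/k$ and $g\leq56y/N$.
\end{proposition}

\begin{proof}
Let $c\geq4k/N$, that is, $T\leq N/16\kappa$. We have $g(0)<\kappa$, and \eqref{sg} gives $g'<0$ wherever $g=2\kappa$. So $g\leq2\kappa$ in this region. Then $[\sin^Nr\,(g-\kappa_0)]'\leq4\kappa^2Tc\sin^Nr$, and integration gives the second bound. Here $s=g/c\leq k/2$, so the last two bounds hold as well.

Now let $c\leq4k/N$. By \eqref{gam} and $\gamma'<0$ we have $k^2\leq f^2+(Nc+1/c)f$. Evaluating where $c=4k/N$ and using that $f$ increases, we get $f\geq k/5$.

We claim that $s\leq H+2y/f$ on $(0,R)$. By \eqref{sg}--\eqref{yf},
$$\Big(\log\frac ys\Big)'=\frac{k^4}{ys}-s-H-2c+2j\leq s(\Theta-1),\qquad\text{where }\Theta=\frac Hs+\frac{2y}{fs}.$$
The functions $H/s$ and $1/f$ decrease. Hence, if $\Theta<1$ at some point, $\Theta$ decreases from that point on. This contradicts $\Theta\to1$ as $r\to R$, and the claim follows. Therefore $s\leq4k+10y/k\leq14y/k$ and $g=cs\leq56y/N$.
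\end{proof}

\subsection{Caps close to the hemisphere}
When $k^2<2N+2$, we do not know that $g$ increases. The next result replaces that property.

\begin{proposition}\label{hemi}
For large $N$, one has $\psi\geq-3/5$. Moreover, if $0\leq r<\tilde r<R$ and
$$\lambda:=\frac{g(r)-g(\tilde r)}{s(\tilde r)-s(r)}>0,$$
then $r>0$ and $2\lambda\cot r+\lambda^2\leq5/4$.
\end{proposition}

\begin{proof}
By Proposition \ref{mono} we may assume $k^2<2N+2$, so that $\kappa\leq3$.

\textbf{Step 1.} \emph{$\kappa_0\geq7/5$.} Since $v'=-P-w'<0$, we have $v(0)>0$. The function $(N+1)\cos^2r-1$ is an eigenfunction of $-\Delta$ with eigenvalue $2N+2>k^2$. By Sturm comparison, $v>0$ up to the point $r_0$ where $\cos r_0=(N+1)^{-1/2}$. As $v(R)<0$, we get $r_0<R$ and $W(r_0)\geq1$. Now $-W'/W=(g+\gamma)\tan r\geq\tan r$ gives $W(0)\geq\sqrt N$. Hence $\kappa_0=\kappa(1-2/W(0))\geq7/5$ for large $N$, by \eqref{kappa}.

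\textbf{Step 2.} \emph{The function $F=\gamma+\kappa_0-2(1+c^2)(1-W/W(0))$ is positive near $0$, and is negative to the right of any point where $F\leq0$.}

First let $x=\sin^2r\leq4/5$. By Proposition \ref{size}, $g+\gamma\leq G:=\kappa+\kappa_0+4\kappa^2T(r)/N$ on $(0,r]$. Since $G/2\in[5/4,3]$, Taylor's formula gives
$$W(r)/W(0)\geq(1-x)^{G/2}\geq1-Gx/2+5x^2/32 .$$
Also $\gamma\geq\kappa-\kappa(\kappa+1)T/N$, because $\gamma'<0$. Hence, for large $N$,
\begin{equation}\label{Fpos}
F\geq5x/16-O(x/N)\geq x/4\qquad(x\leq4/5).
\end{equation}

Next write $F=F_1+F_2$, where $F_1=\gamma+\kappa_0-2(1+c^2)$ and $F_2$ is positive and strictly decreasing. At $x=4/5$ we have $F_1\geq14/5-5/2-O(1/N)>0$. Put $z=-\gamma'/(c(1+c^2))$, so that $F_1'=c(1+c^2)(4-z)$. By \eqref{gam}, $z(0+)=0$ and
$$cz'=2(f^2+f/c)-(2\gamma+1+(N-2)c^2)z .$$
At $z=4$ the right-hand side is strictly increasing in $r$. So once $z$ reaches $4$, it stays at or above $4$. Thus $F_1$ first increases and then decreases. Beyond $x=4/5$, the function $F$ is positive while $F_1$ increases, and strictly decreasing afterwards. This proves Step 2.

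\textbf{Step 3.} \emph{$g\geq\kappa_0$.} In the variable $t=\cos r$ we have $\Delta=(1-t^2)\partial_t^2-Nt\partial_t$, $t\partial_tU=gU$ and $t\partial_tw=-\gamma w$. Also $\Delta(t\partial_t)=(t\partial_t)\Delta+2\partial_t^2$. We apply this to $(\Delta+k^2)U=2k^2w$, and use $U_{tt}=(1+c^2)(\Delta U+NgU)$ and $k^2-N\kappa_0=2k^2/W(0)$. For $E=(g-\kappa_0)U$ this gives
$$\Delta E+k^2E-2N(1+c^2)E=-2k^2wF .$$
So the smooth even function $Z=E/\sin^2r$ satisfies $Z(R)=0$ and
\begin{equation}\label{Zeq}
Z''+(N+3)cZ'-(2N+2-k^2)Z=-2k^2wF/\sin^2r .
\end{equation}
We have $Z>0$ just to the left of $R$. Indeed, $g\to\infty$ if $R<\pi/2$. If $R=\pi/2$, then $g\to2$, while the test function $\cos^2r$ gives $k^4\leq8N(N+1)/3$, so $\kappa_0<\kappa<2$.

Suppose $Z$ has a negative minimum at $r_1$. By \eqref{Zeq} and \eqref{Fpos}, $r_1>0$ and $F(r_1)\leq0$. Then $F<0$ on $(r_1,R)$. But $Z$ has a positive maximum in that interval, where \eqref{Zeq} forces $F\geq0$. This contradiction proves Step 3.

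\textbf{Step 4.} \emph{Conclusion.} Proposition \ref{mono} now gives $\psi\geq-3/5$, and Step 3 excludes $r=0$. By \eqref{sg},
\begin{equation}\label{mu0}
\frac{g'}{s'}=\frac{c\psi}{1+c^2+\psi}\geq-\mu_0(c),\qquad\mu_0(c)=\frac{3c}{5c^2+2}.
\end{equation}
Note that $2c\mu_0+\mu_0^2\leq6/5$. Write $c=\cot r$. If $c\leq1/5$, then $\lambda\leq3c/2$ and the claim holds.

Let $c\geq1/5$. Then $g(r)-g(\tilde r)\leq g(r)-\kappa_0=O(T/N)$, by Step 3 and Proposition \ref{size}. If $s(\tilde r)-s(r)\geq N^{-1/2}\tan r$, then both $\lambda$ and $c\lambda$ are $O(N^{-1/2})$. Otherwise
$$\tan\tilde r\leq s(\tilde r)/\kappa_0\leq(1+O(N^{-1/2}))\tan r,$$
and \eqref{mu0} gives $\lambda\leq(1+O(N^{-1/2}))\mu_0(c)$. In both cases the claim holds for large $N$.
\end{proof}

\section{From $\RCD(N-1,N)$ to needles: proof of Theorem \ref{main}}

\subsection{A first-order lower bound}
The function $s$ maps $[0,R)$ onto $[0,\infty)$. For $a>0$ and $p\geq0$, define $\tilde r$ by $s(\tilde r)=p/a$, and put
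$$\Gamma(a,p)=a\,g(\tilde r),\qquad\Gamma(0,p)=p\cot R .$$
Then $\Gamma\geq0$ is $1$-homogeneous, and $\Gamma=p\cot\tilde r$ when $p>0$. Its derivatives are the following functions, evaluated at $\tilde r$:
$$\mu:=\Gamma_p=\frac{c\psi}{1+c^2+\psi},\qquad\eta:=\Gamma_a=\frac{(1+c^2)s^2}{s'}>0 .$$
Both have finite limits as $\tilde r\to R$, and $\mu=0$ when $p=0$. So $\Gamma$ is Lipschitz on the closed quadrant and $C^1$ away from the origin.

If $\psi\geq0$, then $0\leq\mu\leq c$ and $c\mu\leq\min\{c^2,g\}$. If $\psi<0$, then \eqref{mu0} applies. With Proposition \ref{size}, this gives for large $N$
\begin{equation}\label{mub}
|\mu\cot\tilde r|\leq2\kappa,\qquad\mu^2\leq2\kappa .
\end{equation}
Set
$$\ell=\Gamma+\mu p,\qquad\mathcal V(a,p)=(2\eta+N-1)p^2-\ell^2-(N-1)\Gamma^2-k^4a^2 .$$

\begin{proposition}\label{first}
Let $u\in D(\Delta)$, $a=|u|$ and $p=|\nabla u|$. Then
$$\int\big((\Delta u)^2-k^4u^2\big)\dd\m\geq\int\Big(1_{\{p>0\}}\Big|\nabla p+\frac\ell p\nabla a\Big|^2+\mathcal V(a,p)\Big)\dd\m .$$
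\end{proposition}

\begin{proof}
Let $\epsilon={\rm sign}\,u$, and let $e=\nabla a/p$ on $\{p>0\}$ and $e=0$ elsewhere. Recall that $p=0$ a.e.\ on $\{u=0\}$. The tensor $B=\epsilon\,\Hess u+\Gamma\,{\rm Id}+\mu p\,e\otimes e$ satisfies $Be=\nabla p+\ell e$ on $\{p>0\}$. We expand the squares on the left of
$$|B|^2+\frac{\big(\epsilon(\Delta u-{\rm tr}\,\Hess u)+(N-n)\Gamma\big)^2}{N-n}\geq1_{\{p>0\}}|\nabla p+\ell e|^2,$$
omitting the second term if $n=N$. This shows that the first two terms of the integrand in \eqref{boch} add up to at least
$$1_{\{p>0\}}|\nabla p+\ell e|^2-2\epsilon\Gamma\Delta u-2\mu\,\nabla p\cdot\nabla a-\ell^2-(N-1)\Gamma^2 .$$
Let $\epsilon_i$ be odd nondecreasing Lipschitz functions with $|\epsilon_i|\leq1$ and $\epsilon_i\to{\rm sign}$. Test $\Delta u$ against $\epsilon_i(u)\min\{\Gamma,M\}\in H^{1,2}$, and drop the nonnegative term containing $\epsilon_i'$. Letting $i\to\infty$ and then $M\to\infty$ gives
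$$-\int\epsilon\Gamma\Delta u\dd\m\geq\int(\eta p^2+\mu\,\nabla p\cdot\nabla a)\dd\m .$$
The claim follows from \eqref{boch}.
\end{proof}

\subsection{A Hamilton--Jacobi inequality}
In this subsection $c,s,g,j,y,\psi$ are evaluated at $r\in(0,R)$, while $\Gamma,\mu,\eta,\ell$ are evaluated at $(a,p)\neq(0,0)$. Define
\begin{gather*}
\mathcal S(r,a,p)=\mathcal C-2p\Gamma,\qquad\mathcal C=-jp^2+2gap-(y+g)sa^2,\\
\mathcal N=p\mathcal S_a-\ell\mathcal S_p,\qquad\mathcal Q_\pm=\mathcal V-\mathcal S_r-H\mathcal S-\tfrac14\mathcal S_p^2\pm\mathcal N .
\end{gather*}

\begin{proposition}\label{HJ}
For large $N$, one has $\mathcal Q_+\geq y(p-sa)^2/20$ and $\mathcal Q_-\geq y(p+sa)^2/40$.
\end{proposition}

\begin{proof}
Since $\mathcal S_p=\mathcal C_p-2\ell$ and $\mathcal S_a=\mathcal C_a-2\eta p$, the terms in $\ell$ and $\eta$ cancel in $\mathcal Q_+$:
$$\mathcal Q_++(N-1)(\Gamma-cp)^2=(N-1)(1+c^2)p^2-k^4a^2-\tfrac14\mathcal C_p^2+p\,\mathcal C_a-\mathcal C_r-H\mathcal C .$$
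Put $K=y+2\psi+1+(N-1)c^2$. By \eqref{sg} and \eqref{jy}, the coefficients of $p^2$, $ap$ and $a^2$ on the right are $K$, $-2sK$ and $s^2K$. With $\zeta=p-sa$ and $\delta=\Gamma-ga$, we have $\Gamma-cp=\delta-c\zeta$. Hence
$$\mathcal Q_+=(y+2\psi+1)\zeta^2+(N-1)\,\delta(2c\zeta-\delta).$$

For $p>0$, the quantity $\delta-c\zeta=(\cot\tilde r-c)p$ has the sign opposite to $\zeta$. So the last term is nonnegative when $\delta\zeta\geq0$, and by continuity also when $p=0$ and $\delta\leq0$. When $\delta\zeta<0$ we have $a>0$, and we apply Proposition \ref{hemi} to the points $r$ and $\tilde r$ in increasing order. It shows that the last term is at least $-\frac54N\zeta^2$, which is at least $-\frac9{10}y\zeta^2$ by \eqref{kappa}. As $2\psi+1\geq-1/5$, the first claim follows.

With $\Xi=\ell-ga=\delta+\mu p$, direct substitution gives
$$\tfrac12\mathcal N=(g-\eta)p^2-(y+\psi+1)sap+\Xi(\ell+jp).$$
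Write $b=p+sa$. We have $\delta=\Gamma(a,p)-\Gamma(a,sa)$ and $(\Gamma^2)_p=2p\mu\cot\tilde r$. So \eqref{mub} yields
$$\Xi^2\leq8\kappa b^2,\qquad|\Gamma^2-g^2a^2|\leq2\kappa b^2,\qquad\ell^2-\Gamma^2\leq6\kappa b^2 .$$
Thus $\Xi\ell=\frac12(\ell^2-g^2a^2+\Xi^2)\leq8\kappa b^2\leq8yb^2/N$. Since $j<s$, Proposition \ref{size} gives $jp\,\Xi\leq28\sqrt{2/N}\,yb^2$ and $gp^2\leq56yb^2/N$. Using $\eta>0$ and $\psi+1>0$, we conclude that
$$\mathcal Q_-=\mathcal Q_+-2\mathcal N\geq\tfrac1{20}y\zeta^2+4ysap-O(N^{-1/2})yb^2\geq\big(\tfrac1{20}-O(N^{-1/2})\big)yb^2 .\qedhere$$
\end{proof}

We fix $N_0$ so that all the preceding statements hold for $N\geq N_0$. It does not depend on $R$.

\subsection{The inequality on a needle}

\begin{proposition}\label{oneD}
Let $N\geq N_0$, $V\leq1/2$, and let $h$ be a needle on $(0,D)$. Let $a,p\geq0$ be locally absolutely continuous, with $a,p,a',p'\in L^2(h)$. Assume that $|a'|\leq p$, that $p=0$ a.e.\ on $\{a=0\}$, and that $\int_{\{a>0\}}h\leq V$. Then
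$$\int_0^DL\,h\geq0,\qquad\text{where }L=1_{\{p>0\}}\Big(p'+\frac\ell pa'\Big)^2+\mathcal V(a,p).$$
If equality holds and $a\not\equiv0$, then $D=\pi$, $h=\rho$ and $p=|a'|$, and $a$ is a multiple of $U(x)$ or of $U(\pi-x)$.
\end{proposition}

\begin{proof}
Outside the open set $\{(a,p)\neq0\}$ we have $L=0$. So it suffices to consider one component $(\alpha,\beta)$ of this set. Its mass $V'$ is at most $V$.

If $0<\alpha$ and $\beta<D$, choose $x_0\in(\alpha,\beta)$ by continuity so that $(\alpha,x_0)$ has the same relative mass in $(0,x_0)$ as $(x_0,\beta)$ has in $(x_0,D)$. Both relative masses then equal $V'$. If $\alpha=0$, take $x_0=0$. Up to reflection, it remains to treat $(x_0,\beta)$ with $\beta<D$.

Let $\hat h$ be the normalized restriction of $h$ to $(x_0,D)$. Define $r(x)$ by $\int_0^{r(x)}\rho=\int_{x_0}^x\hat h$. Then $r(\beta)\leq R$, and $\theta:=1/r'=\rho(r)/\hat h\leq1$ by \eqref{LG}. Write $a'=-\tau p$ with $|\tau|\leq1$, taking $\tau=0$ where $p=0$, and put $\xi=p'-\ell\tau$. Since $p'=0$ a.e.\ on $\{p=0\}$, we have $L=\xi^2+\mathcal V$ a.e. Moreover,
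$$\frac{\rm d}{{\rm d}x}\big[\rho(r)\mathcal S(r,a,p)\big]=\hat h\,\big[\mathcal S_r+H\mathcal S+\theta(\mathcal S_p\xi-\tau\mathcal N)\big].$$
Using $\xi^2-\theta\mathcal S_p\xi\geq-\mathcal S_p^2/4$, we obtain
\begin{equation}\label{cal}
L\,\hat h\geq\frac{\rm d}{{\rm d}x}\big[\rho(r)\mathcal S\big]+\hat h\,\Big(\frac{1+\theta\tau}2\mathcal Q_++\frac{1-\theta\tau}2\mathcal Q_-\Big).
\end{equation}

Both boundary terms vanish. Near $\beta$, we have $p^2=o(\beta-x)$, $a^2=o((\beta-x)^3)$ and $R-r\geq\beta-x$. Also $|\mathcal S|\leq C\,(p^2/(R-r)+a^2/(R-r)^2)$ there, so $\mathcal S\to0$.

Near $x_0$, we have $|\mathcal S|\leq C(a^2+p^2)$, $\rho(r)\to0$ and $\rho(r)\leq\hat h$. If $\hat h(x_0+)>0$, then $a$ and $p$ are bounded near $x_0$ and we are done. Otherwise $\hat h$ increases on some interval $(x_0,x_1)$, and there
$$\hat h(x)p(x)^2\leq2\hat h(x)p(x_1)^2+2(x_1-x_0)\int p'^2\hat h .$$
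Letting $x\to x_0$ and then $x_1\to x_0$ gives $\hat hp^2\to0$. The same holds for $a$.

Integrating \eqref{cal} and using Proposition \ref{HJ} proves the inequality.

In the case of equality, $\mathcal Q_->0$ forces $\theta=\tau=1$, and then $\mathcal Q_+=0$ forces $p=sa$. So $r=x-x_0$, and $a$ is a positive multiple of $U(r)$. As $a(\beta)=0$, we get $r(\beta)=R$ and $\hat h=\rho(r)$ on $(x_0,\beta)$. Then $\hat h(x_0+)=0$, so $x_0=0$ and $h=\hat h$. Sturm comparison gives $h\leq\rho$ on $(R,D)$. Since both densities have mass one, $D=\pi$ and $h=\rho$. The component has mass $V$, so there is no other.
\end{proof}

\subsection{Concluding the proof of \eqref{ineq}}
Let $u\neq0$, and decompose $\m$ into needles with respect to $A=\{u\neq0\}$, as in \S\ref{needles}. On a.e.\ needle, $a=|u|$ and $p=|\nabla u|$ satisfy the hypotheses of Proposition \ref{oneD}. By \eqref{lin}, the integrand on the right in Proposition \ref{first} is at least $L$. Integrating over the needles gives \eqref{ineq}. \hfill$\square$

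\section{Sharpness, rigidity and stability: proof of Theorem \ref{rigid}}

\textbf{Step 1.} \emph{Sharpness.} On a suspension, put $d_0={\sf d}(x_0,\cdot)$. Then $\m$ pushes forward under $d_0$ to the model measure, and $\Delta$ acts on functions of $d_0$ as in the model. The functions $U(td_0)$, $t>1$, belong to $H^{2,2}_0(B_R(x_0))$. Their quotients tend to $\Lambda_N(V)$ as $t\to1$. With Theorem \ref{main}, this proves (i).

\textbf{Step 2.} \emph{Rigidity.} Suppose equality holds in \eqref{ineq}. Then it holds in Proposition \ref{oneD} on a.e.\ needle, and $a\not\equiv0$ there because $\m_q(A)=\m(A)>0$. So a.e.\ needle has length $\pi$. Let $x_0,x_1$ be the endpoints of one of them. By Ketterer's maximal diameter theorem \cite{Ke}, together with \cite{CMi}, $X$ is a spherical suspension over an $\RCD(N-2,N-1)$ space with poles $x_0,x_1$.

Put $d_i={\sf d}(x_i,\cdot)$, so that $d_0+d_1=\pi$. The function $\varphi$ is $1$-Lipschitz and $|\varphi(x_0)-\varphi(x_1)|=\pi$. Hence $\varphi={\rm const}\pm d_0$, and a.e.\ needle joins the poles. Parametrize the needles by $d_0$.

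Inequality \eqref{lin} for the pair $(u,d_0)$ gives $u'=\nabla u\cdot\nabla d_0$. Since $|\nabla u|=|u'|$, it follows that $\nabla u=u'\nabla d_0$. On a.e.\ needle, $u$ is a multiple of $U(d_0)$ or of $U(d_1)$. Therefore $u/U(d_i)$ has zero gradient on the connected open set $B_R(x_i)$, and is constant there. As $\m(\{u\neq0\})\leq V$, one of the two constants is zero. This proves (ii).

\textbf{Step 3.} \emph{Stability.} If (iii) fails, there are spaces $X_i$ staying away from the suspensions, and functions $u_i$ with
$$\|u_i\|_{L^2}=1,\qquad\m_i(\{u_i\neq0\})\leq V,\qquad\limsup\|\Delta u_i\|_{L^2}^2\leq\Lambda_N(V).$$
By the compactness and stability results of \cite{GMS,AH}, a subsequence converges to an $\RCD(N-1,N)$ space. Along it, $u_i\to u$ strongly in $L^2$ and $\Delta u_i\to\Delta u$ weakly. Passing to the limit in $\int\min\{M|u_i|,1\}\dd\m_i\leq V$ and letting $M\to\infty$ gives $\m(\{u\neq0\})\leq V$. So $u$ gives equality in \eqref{ineq}, and the limit space is a suspension by (ii). This is a contradiction. \hfill$\square$

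\section{Round spheres: proof of Theorem \ref{sphere}}

By Rellich's theorem and Fatou's lemma, the quotient $\int(\Delta u)^2/\int u^2$ attains its minimum $\Lambda\leq\Lambda_n(V)$ among functions with $\m(\{u\neq0\})\leq V$. Let $u$ be a minimizer with $\int u^2\dd\m=1$, and let $A=\{u\neq0\}$. It suffices to show that $u$ is a multiple of $U({\sf d}(x_0,\cdot))$ for some $x_0$.

\textbf{Step 1.} \emph{Second variation.} Let $o$ minimize the $C^1$ function $o\mapsto\int_A{\sf d}(o,\cdot)\dd\m$. In polar coordinates $(r,\omega)\in(0,\pi)\times\mathbb S^{n-1}$ around $o$, this gives $\int_A\omega_i\dd\m=0$ for $i=1,\dots,n$. Let $\Phi^i_t$ be the flow of $X_i=\nabla_\omega\omega_i$, which fixes $r$. We have
$${\rm div}X_i=-(n-1)\omega_i,\qquad\sum_iX_i^2=\Delta_\omega .$$
The second identity shows that $\sum_i\partial_t^2|_{t=0}\int\phi\circ\Phi^i_t\dd\m=0$ for every $\phi\in L^1$.

Put $E_i(t)=\int(\Delta(u\circ\Phi^i_t))^2\dd\m$, and let $\Delta_r$ be the radial part of $\Delta$. After a change of variables, $E_i(t)$ is the integral of a quadratic expression in $\Delta_ru$, $\sin^{-2}r\,\Delta_\omega u$ and $\sin^{-2}r\,\nabla_\omega u$. Its coefficients are smooth in $(t,\omega)$. By Hardy's inequality, these three terms are bounded in $L^2$ by $C\|u\|_{W^{2,2}}$. Smooth functions vanishing near the poles are dense in $W^{2,2}$. Hence $u\circ\Phi^i_t\in W^{2,2}$, $E_i$ is smooth, and $E_i''(0)$ is a continuous quadratic form on $W^{2,2}$.

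Since $0<\m(A)<1$, there is a smooth vector field, vanishing near the poles, whose divergence has nonzero integral over $A$. Let $\Psi_\tau$ be its flow. Let $\mathcal F^i(t,\tau)$ be the quotient of $u\circ\Phi^i_t\circ\Psi_\tau$, and $\mathcal G^i(t,\tau)$ the measure of the set where this function is nonzero. Both are smooth. At the origin, $\mathcal G^i_t=0$ and $\mathcal G^i_\tau\neq0$. Minimality along the curve $\mathcal G^i=\m(A)$ gives, at the origin,
$$\mathcal F^i_t=0,\qquad\mathcal F^i_{tt}-(\mathcal F^i_\tau/\mathcal G^i_\tau)\,\mathcal G^i_{tt}\geq0 .$$
The ratio $\mathcal F^i_\tau/\mathcal G^i_\tau$ does not depend on $i$. Summing over $i$ and using the identity above for $\phi=1_A$ and $\phi=u^2$, we obtain
\begin{equation}\label{stab}
\mathcal T(u):=\tfrac12\sum_iE_i''(0)\geq0 .
\end{equation}

\textbf{Step 2.} \emph{Computation of $\mathcal T$.} For smooth $u$ vanishing near the poles,
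$$\mathcal T(u)=\sum_i\|\Delta X_iu\|^2+\langle\Delta u,\Delta\Delta_\omega u\rangle .$$
This form is $O(n)$-invariant, so it is diagonal with respect to spherical harmonics. Take $u=\phi(r)Y(\omega)$, with $Y$ normalized, of degree $\nu\geq1$ and eigenvalue $\lambda=\nu(\nu+n-2)$. Put $\sigma=2\nu+n-2$.

Write $\omega_iY=Y_i^++Y_i^-$, where $Y_i^\pm$ has degree $\nu\pm1$, hence eigenvalue $\lambda+1\pm\sigma$. Computing $\Delta_\omega(\omega_iY)$ gives $X_iY=-\nu Y_i^++(\nu+n-2)Y_i^-$. From $\sum\omega_i^2=1$ and $\sum\omega_iX_i=0$ we get $\sum\|Y_i^+\|^2=(\nu+n-2)/\sigma$ and $\sum\|Y_i^-\|^2=\nu/\sigma$.

Let $e(\lambda)=\int(\Delta_r\phi-\lambda\phi/\sin^2r)^2\rho=e_0+2\lambda e_1+\lambda^2e_2$. Then
\begin{align*}
\mathcal T(u)&=\frac\lambda\sigma\big[\nu\,e(\lambda+1+\sigma)+(\nu+n-2)\,e(\lambda+1-\sigma)\big]-\lambda e(\lambda)\\
&=-\lambda\big[2(n-3)e_1+\big(2(n-5)\lambda-(n-3)^2\big)e_2\big].
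\end{align*}
Here $e_2=\int\phi^2\rho/\sin^4r$, and integration by parts gives
$$e_1=\int\frac{\phi'^2\rho}{\sin^2r}+\int\frac{(n-3)\cos^2r-1}{\sin^4r}\,\phi^2\rho .$$
Since $\lambda\geq n-1$, we have $2(n-5)\lambda-(n-3)^2-2(n-3)\geq(n-1)(n-7)\geq0$. Radial functions contribute zero to $\mathcal T$. Summing over harmonics and using density, we find for every $u\in W^{2,2}$
$$\mathcal T(u)\leq-2(n-3)^2\int\frac{\cos^2r}{\sin^4r}\,|\nabla_\omega u|^2\dd\m .$$
By \eqref{stab}, the minimizer depends only on $r$.

\textbf{Step 3.} \emph{Exclusion of belts.} The minimizer is $C^1$ on $(0,\pi)$. Let $J$ be a component of $\{(u,u')\neq0\}$, viewed also as a subset of $\mathbb S^n$. Then $\m(J)\leq V$, and $u1_J$ is again a minimizer.

Suppose that $J$ is a belt, that is, $\bar J\subset(0,\pi)$. Then $u1_J$ is a first clamped eigenfunction of $\Delta_r^2$ on $J$. This operator is a product of first-order operators, hence disconjugate. So its clamped Green function is positive \cite[Chapter 3]{Co}, and we may assume $u>0$ on $J$.

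We now follow Szeg\H o and Talenti \cite{Sz,Ta}. Let $F$ be the nonincreasing rearrangement of the signed function $-\Delta u|_J$ on the cap $[0,R']$ of measure $\m(J)$. Put
$$\tilde U(r)=\int_r^{R'}\frac1{\rho(x)}\Big(\int_0^xF\rho\Big)\dd x .$$
As $\int_J\Delta u\dd\m=0$, the function $\tilde U$ is clamped at $R'$, and $\|\Delta\tilde U\|=\|\Delta u\|_{L^2(J)}$. For $0<t<\max_Ju$, let $r_t$ be the radius of the cap with the same measure as $J\cap\{u>t\}$. This superlevel set is not a cap. The isoperimetric, Cauchy--Schwarz and Hardy--Littlewood inequalities give, for a.e.\ $t$,
$$\rho(r_t)^2<{\rm Per}(J\cap\{u>t\})^2\leq-\rho(r_t)r_t'\int_{J\cap\{u>t\}}(-\Delta u)\dd\m\leq-\rho(r_t)r_t'\int_0^{r_t}F\rho .$$
Integration yields $t<\tilde U(r_t)$, so $\|\tilde U\|>\|u\|_{L^2(J)}$. Hence $\Lambda>\Lambda_n(\m(J))\geq\Lambda_n(V)$, a contradiction.

Thus $J$ is a cap, and $\Lambda\geq\Lambda_n(\m(J))$. By Lemma \ref{model}, $\m(J)=V$, $\Lambda=\Lambda_n(V)$, and $u$ is a multiple of the eigenfunction of that cap. \hfill$\square$

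\section{Examples}

\begin{example}\rm
Let $M$ be a closed connected Riemannian manifold of dimension $n\geq N_0$ with ${\rm Ric}\geq n-1$. Every open set of volume fraction $V\leq1/2$ has principal frequency at least that of the cap of $\mathbb S^n$ with the same volume fraction. Equality forces ${\rm diam}\,M=\pi$, so $M$ is the round sphere by Cheng's theorem.
\end{example}

\begin{example}\rm
Theorems \ref{main} and \ref{rigid} also apply to weighted manifolds of any dimension whose $N$-Bakry--\'Emery Ricci tensor is at least $N-1$, for some real $N\geq N_0$. They apply as well to measured Gromov--Hausdorff limits of such manifolds, which may be singular or collapsed.
\end{example}

\begin{thebibliography}{99}
\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below. \textit{Invent. Math.} 195 (2014), 289--391.
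\bibitem{AH} L. Ambrosio, S. Honda, Local spectral convergence in ${\sf RCD}^*(K,N)$ spaces. \textit{Nonlinear Anal.} 177 (2018), 1--23.
\bibitem{AB} M. Ashbaugh, R. Benguria, On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions. \textit{Duke Math. J.} 78 (1995), 1--17.
\bibitem{AL} M. Ashbaugh, R. Laugesen, Fundamental tones and buckling loads of clamped plates. \textit{Ann. Sc. Norm. Super. Pisa} 23 (1996), 383--402.
\bibitem{CMi} F. Cavalletti, E. Milman, The globalization theorem for the Curvature-Dimension condition. \textit{Invent. Math.} 226 (2021), 1--137.
\bibitem{CM} F. Cavalletti, A. Mondino, Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds. \textit{Invent. Math.} 208 (2017), 803--849.
\bibitem{Co} W.A. Coppel, Disconjugacy. Lecture Notes in Math. 220, Springer, 1971.
\bibitem{DSZ1} G. Dai, Y. Sun, Y. Zhang, Rayleigh's conjecture for clamped plates in dimensions four and five. arXiv:2611.29957.
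\bibitem{DSZ2} G. Dai, Y. Sun, Y. Zhang, Proof of the P\'olya--Szeg\H o conjecture up to dimension 47. arXiv:2611.15243.
\bibitem{DGP} C. Debin, N. Gigli, E. Pasqualetto, Quasi-continuous vector fields on RCD spaces. \textit{Potential Anal.} 54 (2021), 183--211.
\bibitem{Gi} N. Gigli, Nonsmooth differential geometry. \textit{Mem. Amer. Math. Soc.} 251 (2018), no. 1196.
\bibitem{GMS} N. Gigli, A. Mondino, G. Savar\'e, Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows. \textit{Proc. Lond. Math. Soc.} 111 (2015), 1071--1129.
\bibitem{Ha} B.-X. Han, Ricci tensor on ${\sf RCD}^*(K,N)$ spaces. \textit{J. Geom. Anal.} 28 (2018), 1295--1314.
\bibitem{Ka} D. Kalaj, The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type. arXiv:2607.20055.
\bibitem{Ke} C. Ketterer, Cones over metric measure spaces and the maximal diameter theorem. \textit{J. Math. Pures Appl.} 103 (2015), 1228--1275.
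\bibitem{Kl} B. Klartag, Needle decompositions in Riemannian geometry. \textit{Mem. Amer. Math. Soc.} 249 (2017), no. 1180.
\bibitem{K1} A. Krist\'aly, Fundamental tones of clamped plates in nonpositively curved spaces. \textit{Adv. Math.} 367 (2020), 107113.
\bibitem{K2} A. Krist\'aly, Lord Rayleigh's conjecture for vibrating clamped plates in positively curved spaces. \textit{Geom. Funct. Anal.} 32 (2022), 881--937.
\bibitem{KM} A. Krist\'aly, A. Mondino, Principal frequency of clamped plates on ${\sf RCD}(0,N)$ spaces: sharpness, rigidity and stability. arXiv:2409.04337.
\bibitem{LS} H.B. Lawson, J. Simons, On stable currents and their application to global problems in real and complex geometry. \textit{Ann. of Math.} 98 (1973), 427--450.
\bibitem{Na} N. Nadirashvili, Rayleigh's conjecture on the principal frequency of the clamped plate. \textit{Arch. Ration. Mech. Anal.} 129 (1995), 1--10.
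\bibitem{Ray} J.W.S. Rayleigh, The Theory of Sound. 2nd ed., Dover, 1945.
\bibitem{Su} D. Suragan, Rayleigh's conjecture in dimensions four and five. arXiv:2611.11250.
\bibitem{Sz} G. Szeg\H o, On membranes and plates. \textit{Proc. Natl. Acad. Sci. USA} 36 (1950), 210--216.
\bibitem{Ta} G. Talenti, On the first eigenvalue of the clamped plate. \textit{Ann. Mat. Pura Appl.} 129 (1981), 265--280.
\bibitem{TZ} Tang, Zhang, Proof of the planar P\'olya--Szeg\H o buckling conjecture. Preprint, 2026, as cited in \cite{Su,DSZ2}.
\bibitem{Xi} Y.L. Xin, Some results on stable harmonic maps. \textit{Duke Math. J.} 47 (1980), 609--613.
\end{thebibliography}
\end{document}
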